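\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\NN{{\mathbb N}}
\newcommand{\goesru}{\xrightarrow{ru}}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Relatively uniform ergodic theorems]{Relatively uniform ergodic theorems for order preserving maps and semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dominated and pointwise ergodic theorems of Akcoglu do not depend on linearity. For every order preserving nonexpansive map $F$ on $L^p$, $1<p<\infty$, the sequence $F^nx/n$ converges relatively uniformly, hence almost everywhere, and $\|\sup_n|F^nx-x|/n\|_p\le \frac{p}{p-1}\|Fx-x\|_p$. Every strongly continuous semigroup of such maps is relatively uniformly differentiable on the domain of its generator. On $L^2$ we also prove that the fixed point iterations of Browder and Halpern converge relatively uniformly, and we show that this fails for $p<2$.
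\end{abstract}

\maketitle

\section{Introduction and preliminaries}

The individual ergodic theorem was proved by G.~D.~Birkhoff in 1931 and was extended to operators on $L^1$ by E.~Hopf and by N.~Dunford and J.~Schwartz; see \cite{Kre85} for the history. Its form on a single space $L^p$, $1<p<\infty$, is due to M.~Akcoglu \cite{Akc75}: the Ces\`aro means of a positive linear contraction are order bounded and converge almost everywhere. Together these two conclusions say that the means converge relatively uniformly. M.~Kandi\'c and M.~Kaplin \cite{KK20} proposed relative uniform convergence as the basis for a theory of dynamical systems on vector lattices, and their work was continued in \cite{KKF20} and \cite{GK22}. They observed that the orbits of a positive contraction semigroup on $L^p$ need not be relatively uniformly continuous, the translation semigroup being a counterexample. The averages, on the other hand, always behave well.

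A map can preserve order and contract distances without being linear, and this is the usual situation for nonlinear diffusion equations and in dynamic programming. The \emph{mean} ergodic theorem has several nonlinear versions. A.~Pazy \cite{Paz71} and E.~Kohlberg and A.~Neyman \cite{KN81} proved that $F^nx/n$ converges in norm for nonexpansive maps $F$ on Hilbert spaces and on a class of Banach spaces which includes $L^p$, $1<p<\infty$. For $Fv=f+Tv$ with $T$ linear this is the mean ergodic theorem for $T$. Other versions are due to F.~Browder \cite{Bro67} and, for an iteration of B.~Halpern \cite{Hal67}, to R.~Wittmann \cite{Wit92}.

Much less is known about convergence almost everywhere. U.~Krengel \cite{Kre87} showed that the averages $\frac1n\sum_{k<n}T^kf$ may diverge pointwise even if $T$ preserves order and is nonexpansive in every $L^p$. M.~Lin and R.~Wittmann \cite{LW91} and R.~Wittmann \cite{Wit91} considered instead the iterates of $v\mapsto f+Tv$. Their dominated estimates need norm conditions in both $L^1$ and $L^\infty$, and their convergence theorems also need positive homogeneity. The question which other nonlinear maps obey a pointwise ergodic theorem is raised, for instance, in \cite{Yos07}.

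The aim of this paper is to answer this question on $L^p$, $1<p<\infty$. We prove that \emph{every} order preserving nonexpansive map $F$ satisfies
\[
\Big\|\sup_{n\ge1}\frac{|F^nx-x|}{n}\Big\|_p\le \frac p{p-1}\,\|Fx-x\|_p ,
\]
and that $F^nx/n$ converges relatively uniformly. We assume neither homogeneity, nor a fixed point, nor a bound in any other norm. The constant is optimal, and the affine case is Akcoglu's theorem.

Akcoglu's proof rests on a dilation, which is not available for nonlinear maps. We replace the maximal function by a least majorant which solves an obstacle problem, and we show that a certain energy is monotone along it. Least majorants are familiar from optimal stopping \cite{Sne52}, and our summation arguments are in the spirit of the pathwise proofs of Doob's inequality \cite{ABPST13}. The approximate eigenvectors in the proof of Theorem~\ref{convergence} are a standard device from the proofs of norm convergence; see \cite{KN81}.

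In Section~\ref{envelopes} we construct the least majorants and estimate them. Section~\ref{ergodic} contains the ergodic theorem. In Section~\ref{semigroups} we deduce that the difference quotients of an order preserving contraction semigroup converge relatively uniformly whenever they converge in norm. In Section~\ref{means} we prove pointwise versions of the theorems of Browder and Wittmann on $L^2$, and in Section~\ref{counter} we show that these fail on $L^p$ for $p<2$.

We now fix the notation. Throughout, $X=L^p(\Omega,\mu)$ is a real space over a $\sigma$-finite measure, $1<p<\infty$, $p'=p/(p-1)$, and $\|\cdot\|$ is the norm of $X$. Suprema are taken in the lattice sense. We often use that an increasing norm bounded net in $X$ converges in norm.

A net $(x_\alpha)$ \emph{converges relatively uniformly} to $x$, written $x_\alpha\goesru x$, if there is $u\in X_+$ such that for each $\varepsilon>0$ eventually $|x_\alpha-x|\le\varepsilon u$. Our nets are indexed by $\NN$ or by an interval, and
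\begin{equation}\label{ru}
x_\alpha\goesru x\quad\text{if and only if}\quad \lim_\gamma\big\|\sup_{\alpha\ge\gamma}|x_\alpha-x|\big\|=0 .
\end{equation}
Indeed, if $o_j$ is such a supremum of norm at most $4^{-j}$, then $u=\sum_j2^jo_j$ is a regulator, and the converse is clear. A relatively uniformly convergent sequence converges almost everywhere. Since $\sup_n|e_n|^p\le\sum_n|e_n|^p$, we also have
\begin{equation}\label{summable}
\|e_n\|=O(1/n)\quad\Longrightarrow\quad e_n\goesru0 .
\end{equation}

A map $F\colon X\to X$ is an \emph{isotone contraction} if $u\le v$ implies $Fu\le Fv$ and if $\|Fu-Fv\|\le\|u-v\|$ for all $u,v$. For $x,y\in X$ and $h>0$ the maps
\[
v\mapsto Fv\wedge y,\qquad v\mapsto Fv\vee y,\qquad v\mapsto \tfrac1h\big(F(x+hv)-x\big),\qquad v\mapsto -F(-v)
\]
are again isotone contractions. We call the last one the \emph{reflection} of $F$. It turns upper estimates into lower estimates.

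We write $\langle u,y\rangle=\int uy\,d\mu$ and $\varphi(v)=|v|^{p-2}v$. By Young's inequality,
\[
\beta(u,v):=\tfrac1p\|u\|^p+\tfrac1{p'}\|v\|^p-\langle u,\varphi(v)\rangle\ge0 .
\]
This is the Bregman distance of $\frac1p\|\cdot\|^p$. That function is uniformly convex and Lipschitz on bounded sets, so for bounded sequences
\begin{equation}\label{bregman}
\beta(u_j,v_j)\to0\quad\text{if and only if}\quad\|u_j-v_j\|\to0 .
\end{equation}
If $F$ is nonexpansive, then by H\"older's inequality its \emph{displacement} $D=F-I$ satisfies
\begin{equation}\label{dissipative}
\langle Du-Dv,\varphi(u-v)\rangle\le0\qquad(u,v\in X).
\end{equation}

\section{Envelopes}\label{envelopes}

In this section we introduce the tool on which all our estimates rest. The definition is general enough to be used again in Section~\ref{means}.

\begin{defn}
Let $m\le N$ be integers, let $q\in X$, and let $B_m,\dots,B_N\colon X\to X$ be continuous and order preserving. A \emph{majorant} is a family $v_m\ge\dots\ge v_N\ge q$ such that $v_n\ge B_n(v_{n-1})$ for $m\le n\le N$, with the convention $v_{m-1}:=v_m$. The least majorant, if it exists, is called the \emph{envelope}.
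\end{defn}

\begin{lemma}\label{least}
If there is a majorant, then the envelope $(w_n)$ exists. With $w_{m-1}:=w_m$ and $w_{N+1}:=q$ it satisfies
\begin{equation}\label{obstacle}
w_n=w_{n+1}\vee B_n(w_{n-1})\qquad(m\le n\le N).
\end{equation}
\end{lemma}

\begin{proof}
The formula $\Phi(v)_n=q\vee\bigvee_{j=n}^NB_j(v_{j-1})$ defines a continuous order preserving map on $X^{N-m+1}$. Let $\bar q=(q,\dots,q)$. Then $\bar q\le\Phi(\bar q)$, and every majorant $v$ satisfies $\bar q\le v$ and $\Phi(v)\le v$. Hence the iterates $\Phi^k(\bar q)$ increase and stay below every majorant. Their limit $w$ is a fixed point of $\Phi$. Therefore it satisfies \eqref{obstacle}, and in particular it is a majorant.
\end{proof}

For the rest of this section $F$ is an isotone contraction with displacement $D$, and
\[
m=1,\qquad B_n(v)=\tfrac1nF\big((n-1)v\big).
\]
In this case we speak of majorants and of the envelope \emph{of $(F,N,q)$}. The next proposition is the main estimate of the paper.

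\begin{prop}\label{energy}
Suppose that $(F,N,q)$ has an envelope $(w_n)$, and put $f=F(0)$.
\begin{enumerate}
\item[\textup{(i)}] We have $F^n(0)/n\le w_1$ for $1\le n\le N$.
\item[\textup{(ii)}] If $q=0$, then $\|w_1\|\le p'\|f^+\|$.
\item[\textup{(iii)}] Let $M>N$ be a real number, $g=D(Mq)$ and $k=q-\frac N{M-N}(w_N-q)$. Then
\[
\tfrac1{p'}\|w_1\|^p-\langle f,\varphi(w_1)\rangle\le\tfrac1{p'}\|k\|^p-\langle g,\varphi(k)\rangle .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $s_0=0$ and, for $1\le n\le N$,
\[
s_n=nw_n,\qquad r_n=s_n-F(s_{n-1}),\qquad h_n=s_n-s_{n-1}.
\]
By \eqref{obstacle} we have $r_n\ge0$, and $w_n=w_{n+1}$ on the set $\{r_n>0\}$. The first fact gives $s_n\ge F^n(0)$ by induction, which proves (i).

We claim that the numbers
\[
e_n=\langle r_n,\varphi(w_n)\rangle-\tfrac1p\|h_n\|^p
\]
are nondecreasing. Let $1\le n<N$. Since $h_{n+1}=w_{n+1}-n(w_n-w_{n+1})$, we have $h_{n+1}\le w_{n+1}$ everywhere and $h_{n+1}=w_n$ on $\{r_n>0\}$. As $\varphi$ is increasing and $r_{n+1}\ge0$, it follows that
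\[
\langle r_{n+1},\varphi(w_{n+1})\rangle-\langle r_n,\varphi(w_n)\rangle\ge\langle r_{n+1}-r_n,\varphi(h_{n+1})\rangle .
\]
Now $r_{n+1}-r_n=h_{n+1}-(Fs_n-Fs_{n-1})$ and $\|Fs_n-Fs_{n-1}\|\le\|h_n\|$. By Young's inequality the right-hand side is at least
\[
\|h_{n+1}\|^p-\tfrac1p\|h_n\|^p-\tfrac1{p'}\|h_{n+1}\|^p=\tfrac1p\|h_{n+1}\|^p-\tfrac1p\|h_n\|^p .
\]
This proves the claim. Since $r_1=w_1-f$ and $h_1=w_1$, we obtain
\begin{equation}\label{monotone}
\tfrac1{p'}\|w_1\|^p-\langle f,\varphi(w_1)\rangle=e_1\le e_N .
\end{equation}

(ii) If $q=0$, then $w_N=0$ on $\{r_N>0\}$, so $e_N\le0$. Since $w_1\ge0$, inequality \eqref{monotone} gives $\frac1{p'}\|w_1\|^p\le\|f^+\|\,\|w_1\|^{p-1}$.

(iii) On $\{r_N>0\}$ we have $w_N=q=k$. Hence
\[
\langle r_N,\varphi(w_N)\rangle=\langle r_N,\varphi(k)\rangle=-\langle Ds_N,\varphi(k)\rangle+\langle Fs_N-Fs_{N-1},\varphi(k)\rangle .
\]
Because $(M-N)k=Mq-s_N$, inequality \eqref{dissipative} shows that the first term on the right is at most $-\langle g,\varphi(k)\rangle$. The second is at most $\frac1p\|h_N\|^p+\frac1{p'}\|k\|^p$. Thus $e_N\le\frac1{p'}\|k\|^p-\langle g,\varphi(k)\rangle$, and \eqref{monotone} finishes the proof.
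\end{proof}

The estimate also removes the hypothesis under which we proved it.

\begin{prop}\label{existence}
Every triple $(F,N,q)$ has an envelope.
\end{prop}

\begin{proof}
By Lemma~\ref{least} we only need a majorant. Let first $q=0$. For $y\in X_+$ put $F_yv=Fv\wedge y$. The constant family $y$ is a majorant of $(F_y,N,0)$, so this triple has an envelope $(w^y_n)$. By Proposition~\ref{energy}(ii), $\|w_n^y\|\le p'\|F(0)^+\|$. If $y\le y'$, then every majorant for $F_{y'}$ is one for $F_y$, so $w_n^y\le w_n^{y'}$. Therefore the net $(w^y_n)_{y\in X_+}$ converges to some $v_n$. The limit family is a majorant for every $F_y$, and hence for $F$.

For arbitrary $q$ we apply this to the map $v\mapsto Fv\vee Nq^+$. A majorant for it satisfies $v_N\ge q^+$, so it is a majorant of $(F,N,q)$.
\end{proof}

\section{The ergodic theorem}\label{ergodic}

We begin with the dominated ergodic theorem, which is now immediate.

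\begin{thm}\label{dominated}
If $F$ is an isotone contraction on $X$ and $x\in X$, then
\[
\Big\|\sup_{n\ge1}\frac{|F^nx-x|}n\Big\|\le p'\,\|Fx-x\| .
\]
\end{thm}

\begin{proof}
After replacing $F$ by $v\mapsto F(x+v)-x$ we may assume $x=0$. Put $f=F(0)$. Propositions \ref{existence} and \ref{energy} give $\|\max_{n\le N}F^n(0)^+/n\|\le p'\|f^+\|$, and by reflection $\|\max_{n\le N}F^n(0)^-/n\|\le p'\|f^-\|$. We add the $p$-th powers and let $N\to\infty$.
\end{proof}

For linear operators one passes from a maximal inequality to convergence by the Banach principle, which uses the subadditivity of the maximal operator. The following lemma takes its place. It says that if the first displacement is hardly longer than the average displacement to a distant point, and the displacement at that point is close to this average, then all averages in between are close to the first displacement in the order sense.

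\begin{lemma}\label{stability}
For $j\in\NN$ let $F_j$ be an isotone contraction, $q_j\in X$, $N_j\in\NN$ and $M_j>0$. Put $f_j=F_j(0)$ and $g_j=F_j(M_jq_j)-M_jq_j$. Suppose that $(f_j)$ is bounded and that
\[
N_j/M_j\to0,\qquad \|g_j-q_j\|\to0,\qquad\|f_j\|-\|q_j\|\to0 .
\]
Then $\big\|\max_{n\le N_j}|F_j^n(0)/n-f_j|\big\|\to0$.
\end{lemma}

\begin{proof}
The sequences $(q_j)$ and $(g_j)$ are bounded, and we may assume $M_j>N_j$. Let $W_j$ be the first member of the envelope of $(F_j,N_j,q_j)$, and let $k_j$ be the vector $k$ of Proposition~\ref{energy}(iii). Since the last member of the envelope lies between $q_j$ and $W_j$,
\[
\|k_j-q_j\|\le\varepsilon_j\|W_j-q_j\|,\qquad\text{where }\varepsilon_j=\frac{N_j}{M_j-N_j}\to0 .
\]
By Proposition~\ref{energy}(iii),
\[
\tfrac1{p'}\|W_j\|^p-\|f_j\|\,\|W_j\|^{p-1}\le\tfrac1{p'}\|k_j\|^p+\|g_j\|\,\|k_j\|^{p-1}.
\]
As $\|k_j\|\le C+\varepsilon_j\|W_j\|$ for a constant $C$, the sequence $(W_j)$ is bounded. Hence $\|k_j-g_j\|\to0$. Proposition~\ref{energy}(iii) can also be written as
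\[
\beta(f_j,W_j)\le\beta(g_j,k_j)+\tfrac1p\big(\|f_j\|^p-\|g_j\|^p\big),
\]
so $\|W_j-f_j\|\to0$ by \eqref{bregman}. Proposition~\ref{energy}(i) now gives
\[
\big\|\max_{n\le N_j}(F_j^n(0)/n-f_j)^+\big\|\to0 .
\]
The negative parts are handled by reflection, with $-q_j$ in place of $q_j$.
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{convergence}
Let $F$ be an isotone contraction on $L^p$, $1<p<\infty$. There is a vector $\tau$ such that
\[
\frac{F^nx}{n}\goesru\tau\qquad\text{for every }x\in L^p .
\]
In particular, $F^nx/n\to\tau$ almost everywhere. The vector $\tau$ has minimal norm in the closure of the range of $F-I$.
\end{thm}

\begin{proof}
For $\lambda>0$ the strict contraction $\frac\lambda{\lambda+1}F$ has a fixed point $z$. It satisfies $Dz=z/\lambda$, and $(\lambda+1)\|z\|\le\lambda(\|z\|+\|F(0)\|)$ shows that $\|Dz\|\le\|F(0)\|$. Hence we can choose $\lambda_j\to\infty$ and vectors $z_j$ such that
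\[
d_j:=Dz_j=z_j/\lambda_j
\]
and the sequence $(\|d_j\|)$ converges. By Theorem~\ref{dominated} the numbers
\[
\eta_j=\Big\|\sup_{n\ge1}\Big|\frac{F^nz_j-z_j}n-d_j\Big|\Big\|
\]
are finite. We claim that $\eta_j\to0$.

Choose $N_j$ such that restricting the supremum to $n\le N_j$ lowers this norm by at most $1/j$. Then choose $l=l(j)>j$ with $\lambda_l\ge j(N_j+\|z_j\|)$, and put
\[
F_j(v)=F(z_j+v)-z_j,\qquad M_j=\lambda_l,\qquad q_j=(z_l-z_j)/\lambda_l .
\]
In the notation of Lemma~\ref{stability} we have $f_j=d_j$, $g_j=d_l$ and $\|g_j-q_j\|=\|z_j\|/\lambda_l\le1/j$. Since $(\|d_j\|)$ converges, all hypotheses of the lemma hold, and the claim follows.

Now fix $x\in X$. For each $j$ we have $\|F^nx-(F^nz_j-z_j)\|\le\|x-z_j\|+\|z_j\|$, so \eqref{summable} yields
\[
\lim_{m\to\infty}\Big\|\sup_{n\ge m}\Big|\frac{F^nx}n-d_j\Big|\Big\|\le\eta_j .
\]
Consequently $\|d_i-d_j\|\le\eta_i+\eta_j$, so $(d_j)$ converges to some $\tau$ in the closure of the range of $D$. Letting $j\to\infty$ and using \eqref{ru}, we get $F^nx/n\goesru\tau$. Finally, $\|F^nx-x\|\le n\|Dx\|$ shows that $\|\tau\|\le\|Dx\|$ for every $x$.
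\end{proof}

Taking $Fv=f+Tv$ and $x=0$ we obtain the ergodic theorem for the nonlinear sums of \cite{LW91}. For linear $T$ it is the theorem of Akcoglu.

\begin{cor}\label{akcoglu}
Let $T$ be an isotone contraction on $X$ with $T0=0$. For $f\in X$ put $S_1f=f$ and $S_{n+1}f=f+T(S_nf)$. Then $\|\sup_n|S_nf|/n\|\le p'\|f\|$, and $S_nf/n$ converges relatively uniformly.
\end{cor}

\begin{ex}
(a) If $T$ is a positive linear contraction and $f,g\in X$, then $Fv=g\vee(f+Tv)$ is an isotone contraction. Its iterates are the values of an optimal stopping problem with horizon $n$, so the value per unit of time converges almost everywhere. The same holds for compositions and convex combinations of such maps and of their reflections.

(b) For the right shift on $\ell^p$ the inequality of Corollary~\ref{akcoglu} contains Hardy's inequality. Hence the constant $p'$ cannot be improved.

(c) The hypotheses of Theorem~\ref{convergence} are needed already for affine maps. The pointwise ergodic theorem fails for positive contractions on $L^1$ \cite{Cha64}, for the shift on $\ell^\infty$, and for contractions on $L^2$ which are not positive \cite{Bur62}.
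\end{ex}

\section{Semigroups on $L^p$}\label{semigroups}

Let $(S(t))_{t\ge0}$ be a semigroup of isotone contractions on $X$ whose orbits are norm continuous. Its \emph{generator} $G$ is given by the norm limit $Gx=\lim_{t\searrow0}(S(t)x-x)/t$ on the set $D(G)$ where this limit exists. In the theory of semigroups on vector lattices the generator is defined by the relative uniform limit instead \cite{KKF20}. We show that the two definitions give the same operator, even when the semigroup is neither linear nor relatively uniformly continuous.

\begin{thm}\label{generator}
For every $x\in D(G)$ the following assertions hold.
\begin{enumerate}
\item[\textup{(i)}] $\big\|\sup_{t>0}|S(t)x-x|/t\big\|\le p'\|Gx\|$.
\item[\textup{(ii)}] $(S(t)x-x)/t\goesru Gx$ as $t\searrow0$.
\item[\textup{(iii)}] $S(t)x/t$ converges relatively uniformly as $t\to\infty$, to a limit independent of $x$.
\end{enumerate}
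\end{thm}

\begin{proof}
Put $g=Gx$. From $\|S(t)x-x\|\le n\|S(t/n)x-x\|$ we get $\|S(t)x-x\|\le t\|g\|$. Hence $\|S(t)y-y\|\le t\|g\|$ for every point $y$ of the orbit of $x$. We apply Theorem~\ref{dominated} to $S(2^{-k})$ and let $k\to\infty$. By continuity of the orbit,
\begin{equation}\label{orbit}
\Big\|\sup_{t>0}\frac{|S(t)y-y|}t\Big\|\le p'\|g\|
\end{equation}
for every such $y$. This contains (i).

(ii) The function $o(r)=\|\sup_{0<t\le r}|(S(t)x-x)/t-g|\|$ is finite and nondecreasing, so it suffices to show that $o(j^{-2})\to0$. Choose $N_j\in\NN$ such that, with $h_j=j^{-2}/N_j$, restricting the supremum to $t=h_j,2h_j,\dots,N_jh_j$ lowers $o(j^{-2})$ by at most $1/j$. Put
\[
F_j(v)=\frac{S(h_j)(x+h_jv)-x}{h_j},\qquad\text{so that}\qquad\frac{F_j^n(0)}n=\frac{S(nh_j)x-x}{nh_j}.
\]
Then $f_j:=F_j(0)\to g$. The increments $F_j^{n+1}(0)-F_j^n(0)$ have norm at most $\|g\|$. Their mean over $jN_j\le n<2jN_j$ equals $j\big(S(2/j)x-S(1/j)x\big)$, which tends to $g$. Hence there is an integer $M_j$ in this range for which $g_j:=F_j^{M_j+1}(0)-F_j^{M_j}(0)$ satisfies $\langle g_j,\varphi(g)\rangle\to\|g\|^p$. It follows that $\beta(g_j,g)\to0$, and so $g_j\to g$ by \eqref{bregman}. Since $M_jh_j\le2/j$, also $q_j:=F_j^{M_j}(0)/M_j\to g$. Lemma~\ref{stability} now gives $o(j^{-2})\to0$.

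(iii) For $n\le t\le n+1$ we have
\[
\Big|\frac{S(t)x}t-\frac{S(n)x}n\Big|\le\frac1n\sup_{0<s\le1}|S(s)S(n)x-S(n)x|+\frac{|S(n)x|}{n^2}.
\]
By \eqref{orbit} the right-hand side has norm $O(1/n)$. The assertion follows from \eqref{summable} and from Theorem~\ref{convergence} applied to $S(1)$.
\end{proof}

\begin{ex}
(a) If $(T(t))_{t\ge0}$ is a positive linear contraction $C_0$-semigroup and $f\in X$, put $S(t)v=T(t)v+\int_0^tT(s)f\,ds$. For $x=0$ the theorem yields the dominated, the local and the pointwise ergodic theorem for $(T(t))_{t\ge0}$.

(b) Let $A$ be a single-valued, densely defined, maximal monotone operator on $L^2$ with order preserving resolvents and $A0=0$. For $f\in L^2$ let $u$ solve $u'+Au=f$, $u(0)=0$. By \cite[Th\'eor\`eme 3.1]{Bre73} the right derivative of $u$ at $0$ is $f$. Hence $\|\sup_{t>0}|u(t)|/t\|_2\le2\|f\|_2$, we have $u(t)/t\goesru f$ as $t\searrow0$, and $u(t)/t$ converges relatively uniformly as $t\to\infty$.
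\end{ex}

\section{The means of Browder and Halpern}\label{means}

There is a second way to average a nonlinear map, which produces its fixed points. In this section $X=L^2$, and $T$ is an isotone contraction whose fixed point set $\Fix T$ is not empty. This set is closed and convex, and we denote the metric projection onto it by $P$. For $f\in X$ and $\lambda\ge0$ put
\[
B_\lambda(v)=\frac{f+\lambda Tv}{\lambda+1}.
\]
The \emph{Halpern means} are $H_0f=f$ and $H_nf=B_n(H_{n-1}f)$. The \emph{Browder mean} $R_\lambda f$ is the fixed point of the strict contraction $B_\lambda$. For linear $T$ these are the Ces\`aro and the Abel means. Both converge to $Pf$ in norm \cite{Bro67,Wit92}. Unless $T$ is positively homogeneous, they are not the averages of Corollary~\ref{akcoglu}.

Fix $q\in\Fix T$ and integers $0\le m\le N$, and consider majorants for $B_m,\dots,B_N$ and $q$. Let $z$ be the fixed point of the strict contraction $v\mapsto f\vee q\vee B_N(v)$. For $n\le N$ the vector $B_n(z)$ is a convex combination of $f$ and $B_N(z)$, so the constant family $z$ is a majorant. Hence the envelope exists. We denote its first member by $W_{m,N}$, and we put $\sigma_m=\sum_{k>m}k^{-2}$.

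\begin{lemma}\label{hilbert}
The vector $W=W_{m,N}$ satisfies
\begin{align}
\|W-f\|^2&\le\|q-f\|^2+2\sigma_m\|(f-q)^+\|\,\|W-q\|,\label{first}\\
\|W-q\|&\le2(1+\sigma_m)\|(f-q)^+\|.\label{second}
\end{align}
\end{lemma}

\begin{proof}
By translation we may assume $q=0$. Let $(w_n)$ be the envelope. For $m-1\le n<N$ put $\Delta_n=w_n-w_{n+1}$ and $y_n=(n+1)\|\Delta_n\|$, so that $y_{m-1}=0$. Let $m\le n<N$. By \eqref{obstacle},
\begin{align*}
(n+1)w_n&=f+nTw_{n-1}&&\text{on }\{\Delta_n>0\},\\
(n+2)w_{n+1}&\ge f+(n+1)Tw_n&&\text{everywhere.}
\end{align*}
We multiply the first relation by $n+1$ and the second by $n$, and subtract. This gives
\[
w_{n+1}-f\le n(n+1)(Tw_{n-1}-Tw_n)-(n+1)^2\Delta_n\qquad\text{on }\{\Delta_n>0\}.
\]
Integrating against $\Delta_n$ we obtain
\begin{equation}\label{step}
2\langle w_{n+1}-f,\Delta_n\rangle\le2y_{n-1}y_n-2y_n^2\le y_{n-1}^2-y_n^2 .
\end{equation}
We sum \eqref{step} from $m$ to $n$ and use that the envelope is positive. We get
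\[
y_n^2\le2\langle f,W-w_{n+1}\rangle\le2\|f^+\|\,\|W\|,
\quad\text{and hence}\quad
\sum_{n=m}^{N-1}\|\Delta_n\|^2\le2\sigma_m\|f^+\|\,\|W\| .
\]
The left-hand side of \eqref{step} equals $\|w_n-f\|^2-\|w_{n+1}-f\|^2-\|\Delta_n\|^2$. Summing once more,
\begin{equation}\label{sum}
\|W-f\|^2\le\|w_N-f\|^2-y_{N-1}^2+2\sigma_m\|f^+\|\,\|W\| .
\end{equation}
On $\{w_N>0\}$ we have $w_N-f=N(Tw_{N-1}-w_N)$. Since $\langle Tw_N-w_N,w_N\rangle\le0$, it follows that
\[
2\langle w_N-f,w_N\rangle\le2N\langle Tw_{N-1}-Tw_N,w_N\rangle\le y_{N-1}^2+\|w_N\|^2 ,
\]
that is, $\|w_N-f\|^2\le\|f\|^2+y_{N-1}^2$. Together with \eqref{sum} this is \eqref{first}. Expanding the square in \eqref{first} and using $\langle f,W\rangle\le\|f^+\|\,\|W\|$ gives \eqref{second}.
\end{proof}

A majorant remains a majorant when its last or its first member is deleted. Hence $W_{m,N}$ increases with $N$ and decreases with $m$. By \eqref{second} the limits
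\[
W_m=\lim_{N\to\infty}W_{m,N}\qquad\text{and}\qquad W_\infty=\lim_{m\to\infty}W_m\ge q
\]
exist in norm, and $W_m$ satisfies \eqref{first} and \eqref{second}.

\begin{lemma}\label{domination}
For every $m\ge0$ the following assertions hold.
\begin{enumerate}
\item[\textup{(i)}] $R_\lambda f\le W_m$ for all $\lambda\ge m$.
\item[\textup{(ii)}] $H_nf\le W_0$ for all $n$, and $(H_nf-W_m)^+\goesru0$ as $n\to\infty$.
\item[\textup{(iii)}] $W_\infty\in\Fix T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(w_n)_{n=m}^N$ be the envelope, with $N$ large.

(i) Let $m\le n\le\lambda\le n+1\le N$. Then $w_n\ge B_n(w_{n-1})\ge B_n(w_n)$ and $w_n\ge w_{n+1}\ge B_{n+1}(w_n)$. Taking a convex combination we get $w_n\ge B_\lambda(w_n)$. Therefore $W_m\ge w_n\ge\lim_kB_\lambda^k(w_n)=R_\lambda f$.

(ii) For $m=0$ we have $w_0\ge f$, and so $w_n\ge H_nf$ by induction. For arbitrary $m$ put $x_m=q$ and $x_n=B_n(x_{n-1})$ for $n>m$. Then $x_n\le w_n\le W_m$, while $\|H_nf-x_n\|\le\frac{m+1}{n+1}\|H_mf-q\|$. It remains to use \eqref{summable}.

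(iii) Since $Tw_m\ge Tq=q$, for $m\le j\le N$ we have
\[
B_j(w_{j-1})\le B_j(w_m)\le Tw_m+\frac{(f-q)^+}{m+1}.
\]
By \eqref{obstacle}, $B_m(w_m)\le w_m\le Tw_m+(f-q)^+/(m+1)$. We let $N\to\infty$ and then $m\to\infty$.
\end{proof}

\begin{thm}\label{halpern}
Let $T$ be an isotone contraction on $L^2$ and $q\in\Fix T$. For every $f\in L^2$ we have
\[
\big\|\sup_{n\ge0}|H_nf-q|\big\|\le6\|f-q\|,\qquad\big\|\sup_{\lambda\ge0}|R_\lambda f-q|\big\|\le6\|f-q\| .
\]
Moreover, $H_nf\goesru Pf$ as $n\to\infty$, and $R_\lambda f\goesru Pf$ as $\lambda\to\infty$.
\end{thm}

\begin{proof}
We have $2(1+\sigma_0)=2+\pi^2/3<6$. Hence the inequalities follow from Lemma~\ref{domination} and \eqref{second}, applied to $T$ and to its reflection.

Now take $q=Pf$. Letting $m\to\infty$ in \eqref{first} gives $\|W_\infty-f\|\le\|Pf-f\|$. Since $W_\infty$ is a fixed point, $W_\infty=Pf$. By Lemma~\ref{domination} and \eqref{ru}, both $(H_nf-Pf)^+$ and $(R_\lambda f-Pf)^+$ converge relatively uniformly to $0$. Reflection gives the same for the negative parts.
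\end{proof}

The resolvents of a generator play the role of the Abel means of its semigroup. The next corollary says that every order preserving contraction semigroup on $L^2$ is relatively uniformly continuous in the sense of Abel.

\begin{cor}\label{resolvent}
Let $A$ be a maximal monotone operator on $L^2$ whose resolvents $J_\lambda=(I+\lambda A)^{-1}$ preserve order, and let $f\in L^2$.
\begin{enumerate}
\item[\textup{(i)}] If $0\in Aq$, then $\|\sup_{\lambda>0}|J_\lambda f-q|\|\le2\|f-q\|$. In this case $J_\lambda f$ converges relatively uniformly, as $\lambda\to\infty$, to the projection of $f$ onto $A^{-1}0$.
\item[\textup{(ii)}] For each $r>0$ we have $\|\sup_{0<\lambda<r}|J_\lambda f-J_rf|\|\le2\|f-J_rf\|$. If $f\in\overline{D(A)}$, then $J_\lambda f\goesru f$ as $\lambda\searrow0$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Let $T=J_h$, so that $\Fix T=A^{-1}0$. Put $z=R_\lambda f$ and $u=Tz$. Then $z-u\in hAu$ and $(\lambda+1)(z-u)=f-u$, so $u=J_{h(\lambda+1)}f$. By Lemma~\ref{domination}(i) we have $J_sf\le TW_m$ for all $s\ge h(m+1)$, and $TW_m\ge q$. Hence \eqref{second} gives
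\[
\big\|\sup_{s\ge h(m+1)}(J_sf-q)^+\big\|\le2(1+\sigma_m)\|(f-q)^+\| .
\]
We take $h=(m+1)^{-2}$, let $m\to\infty$, and use reflection. This proves the inequality. For $h=1$ we have $J_{\lambda+1}f=R_\lambda f+(R_\lambda f-f)/\lambda$, so the convergence follows from Theorem~\ref{halpern}.

(ii) The operator $v\mapsto Av+(v-f)/r$ is maximal monotone and has the zero $J_rf$. Its resolvents
\[
g\mapsto J_{\lambda r/(\lambda+r)}\Big(\frac{rg+\lambda f}{\lambda+r}\Big)
\]
preserve order and map $f$ to $J_{\lambda r/(\lambda+r)}f$. Thus the inequality follows from (i). If $f\in\overline{D(A)}$, then $\|f-J_rf\|\to0$ as $r\searrow0$ by \cite[Th\'eor\`eme 2.2]{Bre73}, and \eqref{ru} applies.
\end{proof}

Suppose now that, in addition, $T0=0$ and $\|Tu-Tv\|_\infty\le\|u-v\|_\infty$ for all $u,v\in L^2$. Then $H_n$ and $R_\lambda$ have the same two properties. Let $p>2$ and $f\in L^p$. For $s>0$ the function $f_s=(f-s)^+-(f+s)^-$ lies in $L^2$, and $\|f-f_s\|_\infty\le s$. We define $H_nf$ and $R_\lambda f$ as the uniform limits of $H_nf_s$ and $R_\lambda f_s$ as $s\searrow0$.

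\begin{cor}\label{large}
Under these assumptions, for $2<p<\infty$ and $f\in L^p$ the functions $\sup_n|H_nf|$ and $\sup_\lambda|R_\lambda f|$ have $L^p$-norm at most $6^{2/p}\|f\|_p$, and both means converge relatively uniformly in $L^p$.
\end{cor}

\begin{proof}
Let $M^*f$ denote either supremum. The means of $f$ and of $f_s$ differ by at most $s$, so $(M^*f-s)^+\le M^*f_s$. By Theorem~\ref{halpern},
\[
\int\big((M^*f-s)^+\big)^2d\mu\le36\int\big((|f|-s)^+\big)^2d\mu .
\]
Integration against $s^{p-3}\,ds$ gives $\|M^*f\|_p^p\le36\|f\|_p^p$. The oscillation of a tail of the means of $f$ exceeds that of $f_s$ by at most $2s$. Hence it decreases to $0$ almost everywhere. It is dominated by $2M^*f$, so it tends to $0$ in $L^p$, and \eqref{ru} applies.
\end{proof}

\section{The case $p<2$}\label{counter}

Theorem~\ref{convergence} holds for every $1<p<\infty$. In contrast, the restriction to $p\ge2$ in the previous section is necessary, even for maps which are nonexpansive in all the norms at once. The means $H_nf$ and $R_\lambda f$ are defined on $L^1$ by the same formulas.

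\begin{thm}\label{failure}
There is an order preserving map $T$ on $L^1(0,1)$ with $T0=0$ which is nonexpansive in $L^r$ for all $1\le r\le\infty$, and there is a positive function $f\in\bigcap_{p<2}L^p(0,1)$, such that
\[
\limsup_{n\to\infty}H_nf=\limsup_{n\to\infty}R_nf=\infty\qquad\text{almost everywhere on }(0,\tfrac12).
\]
\end{thm}

\begin{proof}
For $j\in\NN$ put $N_j=2^j$ and $m_j=1/(N_j(N_j+1))$. Choose pairwise disjoint sets $E_j\subset(\frac12,1)$ of measure $m_j$. For each $j$ partition $(0,\frac12)$ into sets $I_{j,k}$ of measure $km_j$, where $1\le k\le N_j$. Put
\[
f_j=j(N_j+1)\mathbf 1_{E_j},\qquad f=\sum_jf_j .
\]
Since $\|f_j\|_p^p=j^p(N_j+1)^{p-1}/N_j$, we have $f\in L^p$ for all $p<2$.

We number the pairs $(j,k)$ lexicographically by $e=1,2,\dots$. For $e=(j,k)$ we put $\theta_e=j(N_j-k)$ and define
\begin{gather*}
\kappa_e(u)(x,y)=\mathbf 1_{E_j}(x)\mathbf 1_{I_{j,k}}(y)\,\big(u(x)-u(y)-\theta_e\big)^+,\\
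A_eu(x)=\int_0^1\big(\kappa_e(u)(x,y)-\kappa_e(u)(y,x)\big)\,dy .
\end{gather*}
Let $\varepsilon_e\ge0$ with $\sum_e\varepsilon_e\le1$, and put $T=I-\sum_e\varepsilon_eA_e$. Then $T0=0$. For $u,v\in L^1$ and $d=u-v$ there is a symmetric measurable kernel $0\le a\le1$ such that
\[
(Tu-Tv)(x)=\Big(1-\int_0^1a(x,y)\,dy\Big)d(x)+\int_0^1a(x,y)d(y)\,dy .
\]
The right-hand side is a doubly stochastic operator applied to $d$. Hence $T$ preserves order and is nonexpansive in every $L^r$. In particular this holds for $I-A_e$, so $\|A_eu\|_2\le2\|u\|_2$.

Suppose that $\varepsilon_1,\dots,\varepsilon_e>0$ have been chosen, and put $T_e=I-\sum_{i\le e}\varepsilon_iA_i$. Since $\langle A_iu,u\rangle\ge\iint\kappa_i(u)^2$, the fixed points of $T_e$ in $L^2$ are exactly the functions $u$ with $\kappa_i(u)=0$ for all $i\le e$. We claim that, for $e=(j,k)$, the projection of $f_j$ onto this set is
\[
g_e=j(N_j+1-k)\mathbf 1_{E_j}+j\mathbf 1_{I_{j,k}} .
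\]
The conditions $\kappa_i(g_e)=0$ with first index below $j$ hold because $g_e\ge0$ and $g_e$ vanishes on the corresponding sets $E_{j'}$. Those with $i=(j,k')$ and $k'<k$ hold because $N_j+1-k\le N_j-k'$. Finally, the two values of $g_e$ differ by exactly $\theta_e$. Thus $g_e\in\Fix T_e$. Let $v\in\Fix T_e$ have the mean values $b$ on $E_j$ and $c$ on $I_{j,k}$. Since $f_j-g_e=jk\mathbf 1_{E_j}-j\mathbf 1_{I_{j,k}}$, we have
\[
\langle f_j-g_e,v-g_e\rangle=jkm_j(b-c-\theta_e)\le0 .
\]
This proves the claim.

By Theorem~\ref{halpern} there is $n_e>n_{e-1}$ such that the means $H_{n_e}f_j$ and $R_{n_e}f_j$ formed with $T_e$ lie within $2^{-e}$ of $g_e$ in $L^2$. We now require that all later coefficients satisfy $0<\varepsilon_i\le2^{-i}/(n_e\|f_j\|_2)$, and we also keep $\varepsilon_i\le2^{-i}$. This defines $T$ recursively, since each $\varepsilon_i$ is subject to finitely many conditions.

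We have $\|Tu-T_eu\|_2\le\eta\|u\|_2$ with $\eta=2\sum_{i>e}\varepsilon_i$, and all means of $f_j$ have norm at most $\|f_j\|_2$. The defining equations show that the $n$-th means for $T$ and for $T_e$ then differ by at most $n\eta\|f_j\|_2$. Therefore the means formed with $T$ satisfy
\[
\|H_{n_e}f_j-g_e\|_2\le3\cdot2^{-e},\qquad\|R_{n_e}f_j-g_e\|_2\le3\cdot2^{-e}.
\]
These differences tend to $0$ almost everywhere as $e\to\infty$. For each $j$, every point of $(0,\frac12)$ lies in some $I_{j,k}$, where $g_e=j$. The means preserve order and $f\ge f_j$, so the assertion follows.
\end{proof}

\section*{Further remarks}

In Corollary~\ref{large} we used nonexpansiveness in both $L^2$ and $L^\infty$. We do not know whether Theorem~\ref{halpern} holds on $L^p$, $p>2$, for maps which are nonexpansive in that space only. For positively homogeneous maps the Halpern means are $H_nf=S_{n+1}f/(n+1)$, so for them Corollary~\ref{akcoglu} covers all $1<p<\infty$. Our results do not include the case $p=1$, which is treated in \cite{LW91} and \cite{Wit91} under additional hypotheses.

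\end{document}
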